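# The scaling exponent 3 for near-optimal matchings and travelling salesman tours in the mean-field model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous and Percus predicted in 2003 that, in the mean-field minimum matching and travelling salesman problems, changing a proportion $\delta$ of the optimal solution raises the cost by a proportion of order $\delta^3$, in every pseudo-dimension $d>0$. We prove this and determine the leading constant. It is an explicit functional of the cavity distribution times one universal number, which is defined by an ordinary differential equation.

## 1. Introduction

Fix $d>0$. We consider three problems on $n$ vertices. A *solution* is, respectively,

- a perfect matching of $K_n$,
- a perfect matching of $K_{n/2,n/2}$ (the random assignment problem),
- a Hamilton cycle of $K_n$ (the travelling salesman problem, TSP).

Put $b=1$ for matchings, where $n$ is even, and $b=2$ for the TSP. The edge lengths are $\xi_e=\Delta^{1/d}l_e$. Here $\Delta$ is the degree of the host graph, and the $l_e>0$ are i.i.d. with $\mathbb P(l_e\le t)\sim t^d$ as $t\downarrow0$. Let $F_n^*$ be an optimal solution, and set
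$$
\varepsilon_n(\delta)=\min\Big\{\frac{\operatorname{len}F-\operatorname{len}F_n^*}{n}:\ F\text{ a solution},\ |F\setminus F_n^*|\ge\delta n\Big\}.
$$

### Previous results

Aldous and Percus [5] proposed classifying optimization problems by the exponent of $\lim_n\varepsilon_n(\delta)$ as $\delta\downarrow0$. From simulations of a cavity recursion they predicted exponent 3 for matching and the TSP, for all $d$. Pagnani, Parisi and Ratiéville [9] independently found this exponent numerically for matching. Aldous, Bordenave and Lelarge proved that the exponent is 2 for minimal spanning trees [3] and for a dynamic programming problem [4].

For the three problems above, the strongest bound we know is qualitative. It is Aldous's *asymptotic essential uniqueness* theorem [2]: for assignment with $d=1$, the excess cost stays bounded away from zero at each fixed $\delta$. We know of no earlier power-law lower bound and no cubic upper bound.

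Convergence of the optimal cost itself is due to Aldous [1, 2] for assignment with $d=1$, to Wästlund [11, 12] for matching and the TSP with $d\ge1$, and to Larsson [8] for matching with $d<1$.

### The result

Let $p(t)=d\,t^{d-1}\mathbf 1_{t>0}$, and let $(\xi_i)$ be a Poisson process of intensity $p$. Write $\min^{[b]}$ for the $b$-th smallest element. The Mézard–Parisi cavity equation is
$$
X\overset{\rm law}=\min\nolimits^{[b]}_i(\xi_i-X_i),\tag{1}
$$
where the $X_i$ are independent copies of $X$. Lemma 2 shows that it has a real-valued solution. Fix one (we do not need uniqueness), and put
$$
G(x)=\mathbb E(x+X)_+^d,\qquad \rho=G',\qquad m=\mathbb E\rho(X),\qquad B=\mathbb E\Big[\rho(X)^2\Big(1+\frac{b-1}{G(X)}\Big)\Big].
$$

In Section 5 we show that there is exactly one $a>0$ for which the solution of
$$
I'=-I/q,\quad J'=qJ,\quad q'=q(I+J)-1-q^2,\qquad I(0)=J(0)=a,\quad q(0)=1,\tag{2}
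$$
is positive and finite on $[0,\infty)$ and satisfies $qJ\to1$. For this solution set
$$
\kappa=2\int_0^\infty I(y)J(y)\,dy\in(0,\infty).
$$

**Theorem 1.** *For each of the three problems and every $d>0$, there is a convex function $\varepsilon:(0,b/2)\to(0,\infty)$, depending only on $b$ and $d$, such that $\varepsilon_n(\delta)\to\varepsilon(\delta)$ in probability for every $\delta\in(0,b/2)$. Moreover,*
$$
\varepsilon(\delta)\sim\frac{4B}{3\kappa^2m^3}\,\delta^3\qquad\text{as }\delta\downarrow0 .
$$

For $b=d=1$, $X$ is logistic and $\rho(X)$ is uniform on $[0,1]$, so $m=1/2$ and $B=1/3$. Thus in the $N\times N$ assignment problem with standard exponential costs, the limiting extra cost of reassigning at least $\delta N$ jobs is asymptotic to $8\delta^3/(9\kappa^2)$.

The theorem settles the mean-field prediction of [5]. We do not address its Euclidean counterpart.

*A numerical check, not used in the proofs.* Numerical integration gives $a\approx0.732$ and $\kappa\approx1.29$. For $b=d=1$, formula (13) below says that a small penalty $s$ on the optimal edges changes a fraction about $\kappa\sqrt{3s/8}$ of them. For $s=0.02,\,0.04,\,0.06$ this is $0.112,\,0.158,\,0.194$. The simulations in [5] gave $0.112,\,0.156,\,0.190$. The prefactor fitted in [5] is not directly comparable with ours: the excess costs tabulated there exceed $s\delta$, so they appear to be normalized differently.

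### Method

Following [5], we lengthen the optimal edges by $\lambda$, shorten the others by $\lambda$, and study the resulting change $h$ in the cavity messages on the limiting tree.

We truncate $h$ slightly above the scale $\sqrt\lambda$. This makes a solution easy to construct and allows a perturbative expansion. A Lyapunov argument shows that the truncation acts with probability smaller than every power of $\lambda$ (Section 4). The law of $h/\sqrt\lambda$ then converges, up to scale, to a limit that depends on neither $b$ nor $d$ (Section 5). Duality turns this into a statement about costs (Section 6). Sections 7 and 8 return to finite graphs.

Constants $c,C>0$ may change from line to line. They depend only on $b$, $d$ and the chosen solution of (1). We write $\omega(x)=(1+|x|)^d$ and $\beta=\min(d,1/2)$.

## 2. The cavity equation

**Lemma 2.** *Equation (1) has a real-valued solution. Every such solution has a positive density $f\le\rho$. The function $\rho(x)=\int p(x+y)f(y)\,dy$ is positive and continuous, and*
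$$
f(x)\le Ce^{-c|x|^d},\qquad \rho(x)+\rho(x)/G(x)\le C\omega(x),\tag{3}
$$
$$
\int|p(x+s+y)-p(x+y)|f(y)\,dy\le C\omega(x)|s|^\beta\qquad(|s|\le1).\tag{4}
$$
*The Markov kernel $P(x,dy)=p(x+y)f(y)\,dy/\rho(x)$ is reversible for $\pi(dx)=f(x)\rho(x)\,dx/m$, and*
$$
P^2(x,dy)\ge c\,\mathbf 1_{[1,2]}(y)\,dy\qquad\text{for all }x.\tag{5}
$$

*Proof.* Let $\bar F(x)=\mathbb P(X>x)$ and $\Psi(g)=\mathbb P(\mathrm{Poisson}(g)<b)$, so that $1-g\le\Psi(g)\le Ce^{-g/2}$. Equation (1) says $\bar F=\Psi\circ G$.

*Existence.* Replace the right side of (1) by its minimum with $T$. This defines a continuous map on the laws on $[-T,T]$, which has a fixed point by the Schauder–Tychonoff theorem. The fixed point satisfies $\bar F\le\Psi\circ G$, with equality below $T$.

Suppose it has a median $-L<0$. Then $G(-L)\ge1/2$, and $G(L+y)\ge y^d/2$ for $y\ge0$. Hence
$$
\tfrac12\le G(-L)=\int_0^\infty\bar F(L+u^{1/d})\,du\le\int_0^\infty\min\{\bar F(L),Ce^{-u/4}\}\,du .
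$$
So $\bar F(L)\ge c$, which gives $G(L)\ge c(2L)^d$. Now $c\le\Psi(G(L))$ forces $L\le C$.

Thus $G(x)\ge(x-C)_+^d/2$, uniformly in $T$. For $t\geq0$ this gives first $\bar F(t)\le Ce^{-ct^d}$ and then $\mathbb P(X\le-t)\le G(-t)\le Ce^{-ct^d}$. A subsequential limit as $T\to\infty$ therefore solves (1). The same tail bounds hold for any real-valued solution, by starting from its median.

*Regularity.* The function $G$ is locally absolutely continuous, so $X$ has density $f=\rho\,G^{b-1}e^{-G}\le\rho\bar F$. Since $X$ is unbounded above, $\rho$ and $f$ are positive.

For $d\ge1$, clearly $\rho\le C\omega$. For $d<1$, the function $p$ is the sum of a bounded function and a function in $L^1\cap L^{1/(1-d/2)}$. Since $f\le\rho$ and $f\in L^1$, Young's inequality improves $f\in L^r$ to $f\in L^{r'}$, where $1/r'=(1/r-d/2)_+$. After finitely many steps we find that $f$, and hence $\rho$, is bounded.

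In all cases, therefore, $f\le C\omega\bar F$. Compare
$$
\rho(x)=\int p(t)f(t-x)\,dt\qquad\text{with}\qquad G(x)=\int p(t)\bar F(t-x)\,dt\ge\bar F(1-x)\ge e^{-C\omega(x)}.
$$
The range $t\le K(1+|x|)$ contributes at most $C_K\omega(x)G(x)$ to $\rho(x)$. For a large constant $K$, the remaining range contributes at most $CG(x)$, by the tail bound. So $\rho\le C\omega G$ and $f\le C\omega\min(\bar F,G)$. This proves (3).

The integral of $|p(t+s)-p(t)|$ over $[k,k+1]$ is at most $C\omega(k)|s|^\beta$. Summing against (3) gives (4), and with it the continuity of $\rho$.

The same summation gives $\rho(x)\le C(1+x)^{d-1}$ for $x\ge0$. So $P(x,dy)\ge c\mathbf 1_{[1,2]}(y)\,dy$ when $x\ge0$. When $x<0$, $P(x,\cdot)$ is carried by $(0,\infty)$. This proves (5). Reversibility is immediate. ∎

By (5), the operator norm of $P^k-\pi$ on $L^\infty(\pi)$ is at most $Ce^{-ck}$. By reversibility and duality, the same holds on $L^1(\pi)$.

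## 3. Perturbed messages on the tree

From now on $\lambda>0$ is small, and
$$
\ell=\log(1/\lambda),\qquad R=\ell^3\sqrt\lambda .
$$
A quantity is *negligible*, written $O(\lambda^\infty)$, if it is $O(\lambda^k)$ for every $k$.

### The recursion

We use a truncated version of the three-variable recursion of [5]. A *message* is a triple $(X,h^+,h^-)\in\mathbb R\times[-R,R]^2$. The superscript indicates whether the edge carrying the message belongs to the unperturbed optimum.

Consider a vertex whose children have edge lengths $\xi_i$ and messages $(X_i,h_i^+,h_i^-)$. Number the children so that $\eta_i=\xi_i-X_i$ increases. For $\tau=\pm1$, put $\tau_i=+1$ for $i<b$, $\tau_b=-\tau$, and $\tau_i=-1$ for $i>b$. Let $a_i=h_i^{\tau_i}+\lambda$. The outgoing message is defined by
$$
X=\eta_b,\qquad \hat h^\tau=\tau\big(\eta_b-\min\nolimits_i^{[b]}(\eta_i+\tau_ia_i)\big),\qquad h^\tau=(-R)\vee(\hat h^\tau\wedge R).\tag{6}
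$$

We always have $|\hat h^\tau|\le R+\lambda$. Call a child $i\ne b$ *close* if $|\eta_i-\eta_b|\le3R$. Only child $b$ and the close children can affect $\hat h^\tau$. If no child is close, then $\hat h^\tau=a_b$. If exactly one child $i$ is close, and $s=|\eta_i-\eta_b|$, then
$$
\hat h^\tau=\begin{cases}a_b\vee(a_i-s)&\text{if }\tau_i=\tau_b,\\ a_b\wedge(s-a_i)&\text{if }\tau_i\ne\tau_b.\end{cases}\tag{7}
$$

Consider the laws of messages for which $X$ has density $f$ and $h^++h^-\ge0$. They form a compact convex set. With Poisson lengths and i.i.d. incoming messages, (6) maps this set into itself. Indeed, passing from $\tau=+1$ to $\tau=-1$ changes only the $b$-th term in the minimum, and increases it by $h_b^++h_b^-+2\lambda$. So $\hat h^++\hat h^-\ge0$, and truncation preserves this.

The map is also weakly continuous. There are almost surely no ties, and the probability that a child with $\xi_i>T$ matters tends to zero uniformly as $T\to\infty$. So the map has a fixed point, and we choose one for each $\lambda$.

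Let $\mu_x^\tau$ be the law of $h^\tau$ given $X=x$, and put
$$
\nu_x^\tau=\int P(x,dy)\,\mu_y^\tau,\qquad \mu=\frac12\int(\mu_x^++\mu_x^-)\,\pi(dx).
$$
The $\eta_i$ form a Poisson process of intensity $\rho$. We therefore have the following description.

> **(C)** Given $X=x$, child $b$ is at $x$. The later children form a Poisson process of intensity $\rho$ on $(x,\infty)$. If $b=2$, child 1 is independent of them and has density $\rho/G(x)$ on $(-\infty,x)$. Given the positions $\eta_i$, the children's messages are independent, with $X_i\sim P(\eta_i,\cdot)$ and $h_i^\tau\sim\nu^\tau_{\eta_i}$.

In particular, by (3), the number $N$ of close children satisfies
$$
\mathbb E[N\mid X=x]\le CR\,\omega(x),\qquad \mathbb E[N(N-1)\mid X=x]\le CR^2\omega(x)^2.\tag{8}
$$

### The tree

In the Poisson weighted infinite tree (PWIT) [1, 6], the edges from each vertex to its children have lengths given by independent Poisson processes of intensity $p$. Let $o$ be the root. Kolmogorov's extension theorem gives messages directed towards $o$ that satisfy (6), and that at each depth are i.i.d. with our fixed-point law and independent of the lengths closer to the root. Then (6) defines a message along every directed edge $u\to v$.

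Define the edge-rooted measure
$$
\mathbf Q[g]=\mathbb E\sum_{v\sim o}g(o,v).
$$
By the Mecke formula, under $\mathbf Q$ the length $\xi$ of $ov$ has intensity $p$, and the two half-trees, with their messages directed towards $ov$, are independent copies of the rooted tree. Hence $\mathbf Q$ is *symmetric* under exchanging $o$ and $v$.

For an edge $e=uv$, put $\eta_{u\to v}=\xi_e-X_{u\to v}$. Define $\tau_e=\pm1$ and $\sigma_e>0$ by
$$
X_{u\to v}+X_{v\to u}-\xi_e=\tau_e\sigma_e .
$$
Let $M=\{e:\tau_e=+1\}$. At each vertex, $M$ consists of the $b$ edges with smallest incoming $\eta$.

Write $h_{u\to v}=h^{\tau_e}_{u\to v}$, and similarly for $\hat h$. Put
$$
\eta'_{u\to v}=\eta_{u\to v}+\tau_e(h_{u\to v}+\lambda).
$$
When $\tau=\tau_e$, the signs $\tau_i$ in (6) are the actual signs of the children's edges. Therefore
$$
\min\nolimits^{[b]}_{w\sim v,\,w\ne u}\eta'_{w\to v}=X_{v\to u}-\tau_e\hat h_{v\to u}.\tag{9}
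$$

Each vertex *selects* the $b$ edges with smallest incoming $\eta'$. There are almost surely no ties. Let $M_\lambda$ be the set of edges selected by both ends. Call an edge *faulty* if $h\neq\hat h$ in either direction. By (9), the two ends of a non-faulty edge agree on whether to select it, and for such an edge
$$
e\in M\,\triangle\,M_\lambda\iff \sigma_e<h_{u\to v}+h_{v\to u}+\lambda.\tag{10}
$$

## 4. The truncation is negligible

We first show that $h$ is almost independent of $X$. Let $\mathcal W$ be the Wasserstein-1 distance, that is, the $L^1$ distance between distribution functions.

**Lemma 3.** *We have $\mu[0,\infty)\ge1/2$, and for both signs $\tau$,*
$$
\int\big[\mathcal W(\mu_x^\tau,\mu)+\mathcal W(\nu_x^\tau,\mu)\big]\,\pi(dx)\le CR^2 .
$$
*For small $\lambda$, we also have $\nu_x^-[-R/10,\infty)\ge1/3$ for all $x\in[1,3]$.*

*Proof.* The first claim follows from $h^++h^-\ge0$.

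If no child is close, then $|h^\tau-h_b^{-\tau}|\le\lambda$. So (8) gives $\mathcal W(\mu_x^\tau,\nu_x^{-\tau})\le CR^2\omega(x)$. Put $u_y^\tau(x)=\mu_x^\tau(y,\infty)$ and $r_y^\tau=u_y^\tau-Pu_y^{-\tau}$. We have just shown that $\int\|r_y^\tau\|_{L^1(\pi)}\,dy\le CR^2$.

Iterate $u_y^\tau=Pu_y^{-\tau}+r_y^\tau$ and use geometric mixing in $L^1(\pi)$. This gives
$$
\|u_y^\tau-\pi(u_y^\tau)\|_1\le C(\|r_y^+\|_1+\|r_y^-\|_1).
$$
Also $|\pi(u_y^+)-\pi(u_y^-)|\le\|r_y^+\|_1$. Integrating in $y$ proves the bound for $\mu_x^\tau$. The bound for $\nu_x^\tau$ follows because $P$ contracts $L^1(\pi)$.

Finally, $\nu_x^-[-R/10,\infty)\ge\frac12-10\,\mathcal W(\nu_x^-,\mu)/R$, and the error term tends to zero in $L^1(\pi)$. By (4), the left side is equicontinuous in $x\in[1,3]$, uniformly in $\lambda$. The last claim follows. ∎

**Lemma 4.** *The probability that $|\hat h^+|>R$ or $|\hat h^-|>R$ is negligible.*

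The proof is a weighted first-moment count, in the spirit of Wästlund's count of near-optimal moves [12]. We weight a message by roughly $e^{h/\sqrt\lambda}$. Drift and branching increase the total weight at rate about $\sqrt\lambda$. But a message of size comparable to $R$ is destroyed, through the second case of (7), at the larger rate $R$.

*Proof.* Put $Y_{u\to v}=\exp\big((h_{u\to v}-\sigma_{uv})/\sqrt\lambda\big)$.

**Step 1: an inequality at one vertex.** Number all the edges at $o$ by increasing incoming $\eta$. Write $X_i,h_i,Y_i$ for the incoming quantities. Put $s_i=\eta_b-\eta_i$ for $i\le b$, and $s_i=\eta_i-\eta_{b+1}$ for $i>b$. Then $\sigma_i=\eta_{b+1}-\eta_b+s_i$.

The $b$-th smallest of $(\eta_i')_{i\ne j}$ is at most $\max_{i\le b}\eta'_i$ if $j>b$. It is at least $\min_{i>b}\eta'_i$ if $j\le b$. In both cases (9) gives
$$
\hat h_j^{\rm out}\le\max_{i:\,\tau_i\ne\tau_j}(h_i+\lambda-s_i).
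$$
The right side is at least $-R$, so it also bounds $h_j^{\rm out}$.

We can improve this for $j=b+1$ on the event
$$
\mathcal K=\{s_{b+2}\le R/10,\ h_{b+2}\ge-R/10\}.
$$
Bound the $b$-th smallest value by the maximum of $\eta_i'$ over $\{1,\dots,b,b+2\}$, omitting the index $i\le b$ with the largest $Y_i$. Index $b+2$ gives the value $s_{b+2}-h_{b+2}-\lambda\le R/5$ in the resulting bound for $\hat h^{\rm out}_{b+1}-\sigma_{b+1}$. The omitted index carries at least half of $\sum_{i\le b}Y_i$. Altogether,
$$
Y_j^{\rm out}\le e^{\sqrt\lambda}\,w_j\sum_{i:\,\tau_i\ne\tau_j}Y_i+e^{\ell^3/5}\mathbf 1_{j=b+1},\qquad w_j=e^{-s_j/\sqrt\lambda}\big(1-\tfrac12\mathbf 1_{\mathcal K}\mathbf 1_{j=b+1}\big).\tag{11}
$$

**Step 2: a test function.** On $\{\pm\}\times\mathbb R$, let $\mathcal P$ be the kernel that flips the sign and moves $x$ by $P$. In the notation of (C), define $k(-,x)=0$ and
$$
k(+,x)=\mathbb P\big(\eta_{b+1}-x\le R/10,\ h^-_{b+1}\ge-R/10\ \big|\ X=x\big).
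$$
Let $g$ be the indicator of $\{+\}\times[1,2]$. By Lemma 3, $k\ge4c_0Rg$ for a constant $c_0>0$. Put $V=(3g+2\mathcal Pg+\mathcal P^2g)/4$. By (5),
$$
V-\mathcal PV=g-\tfrac14(g+\mathcal Pg+\mathcal P^2g+\mathcal P^3g)\le g-c.
$$
So $\chi=1-c_0RV$ takes values in $[\frac12,1]$ and satisfies
$$
(1-k/2)\,\mathcal P\chi\le\mathcal P\chi-c_0Rg\le\chi-cR .
$$

**Step 3: symmetry.** Let $S=\mathbf Q[Y_{v\to o}\,\chi(\tau_{ov},X_{o\to v})]$. Given $X_{o\to v}=x$, the variable $\eta_{v\to o}$ has intensity $\rho$, and $\sigma_{ov}=|\eta_{v\to o}-x|$. So the $\mathbf Q$-integral of $Y_{v\to o}$ over $\{X_{o\to v}\in dx\}$ is at most $Ce^{\ell^3}\omega(x)f(x)\,dx$. In particular $S<\infty$.

By the symmetry of $\mathbf Q$ and (11),
$$
S=\mathbb E\sum_jY_j^{\rm out}\chi(\tau_j,X_j)\le e^{\ell^3/5}+e^{\sqrt\lambda}\,\mathbb E\sum_iY_i\sum_{j:\,\tau_j\ne\tau_i}w_j\chi(\tau_j,X_j).
$$
Regard the last expectation as a $\mathbf Q$-integral over the edge $i=ov$. Both $Y_i$ and $\tau_i$ depend on the half-tree at $o$ only through $x=X_{o\to v}$. Given $x$, the other edges at $o$ are the children described in (C).

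If $\tau_i=+1$, the edges of opposite sign are children $b,b+1,\dots$, and $\mathcal K$ is the event defining $k(+,x)$. If $\tau_i=-1$, they are children $1,\dots,b$. In both cases $s_j=|\eta_j-x|$.

Child $b$ therefore contributes $((1-k/2)\mathcal P\chi)(\tau_i,x)$ to the conditional mean of the inner sum. By (3), the other children contribute at most $C\omega(x)\sqrt\lambda$. Since $R=\ell^3\sqrt\lambda$, this conditional mean multiplied by $e^{\sqrt\lambda}$ is at most
$$
\chi(\tau_i,x)-cR+C\omega(x)\mathbf 1_{\omega(x)>\ell^2}.
$$
Cancelling $S$, we obtain
$$
cR\,\mathbf Q[Y_{v\to o}]\le e^{\ell^3/5}+Ce^{\ell^3}\,\mathbb E[\omega(X)^2;\ \omega(X)>\ell^2].
$$
Thus $e^{-\ell^3}\mathbf Q[Y_{v\to o}]$ is negligible.

**Step 4: removing the weight.** Fix $\tau$ and let $\mathcal E=\{h^\tau>R-\lambda\}$. Restrict the last integral to edges with sign $\tau$ and $\sigma<\sqrt\lambda$ whose incoming message lies in $\mathcal E$. Let tildes denote an independent copy. Since $\rho\ge f$,
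$$
e^{2-\ell^3}\mathbf Q[Y_{v\to o}]\ge\mathbb P\big(\mathcal E,\ 0<\tau(X-\tilde X)<\sqrt\lambda\big)\ge\tfrac12\,\mathbb P\big(\mathcal E,\ \tilde{\mathcal E},\ |X-\tilde X|<\sqrt\lambda\big).
$$
Cover $[-1/\lambda,1/\lambda]$ by disjoint intervals of length $\sqrt\lambda$. By Cauchy–Schwarz, the right side is at least $c\lambda^{3/2}\,\mathbb P(\mathcal E,|X|\le1/\lambda)^2$. So $\mathbb P(\mathcal E)$ is negligible.

Truncation in (6) requires $a_i>R$ for some child with $\eta_i\le\eta_b+3R$. Its probability is therefore at most
$$
\mathbb P(X>1/\lambda)+\sum_\tau\mathbb E\big[(1/\lambda+1+X)_+^d;\ h^\tau>R-\lambda\big],
$$
which is negligible. ∎

Let $p_\lambda$ be the probability in Lemma 4. For any weight $0\le z(o,v)\le1$ and any $T>0$,
$$
\mathbf Q[z\mathbf 1_{\rm faulty}]\le2T^dp_\lambda+\mathbf Q[z\xi]/T .
$$
Taking $T$ to be an arbitrary power of $1/\lambda$, we get
$$
\mathbf Q[z\mathbf 1_{\rm faulty}]=O(\lambda^\infty),\quad\text{uniformly over weights with }\mathbf Q[z\xi]\le C.\tag{12}
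$$
This applies to the indicator that $o$ selects $ov$, since a selected edge has $\xi\le X_{o\to v}+X_{v\to o}+1$.

## 5. The universal scaling limit

Put $t=\sqrt{2m\lambda/B}$. Let $Z_\lambda$ have the law of $h/t$, where $h\sim\mu$. For a test function $\psi$, define
$$
\mathcal A\psi(z,z')=\int_0^\infty\big[\psi(z\vee(z'-s))+\psi(z\wedge(s-z'))-2\psi(z)\big]\,ds .
$$
In this section a prime on a random variable denotes an independent copy.

**Lemma 5.** *If $\psi\in C^2$ has derivatives of polynomial growth, then*
$$
\mathbb E\big[\psi'(Z_\lambda)+\mathcal A\psi(Z_\lambda,Z'_\lambda)\big]\to0\qquad\text{as }\lambda\downarrow0 .
$$

*Proof.* Let $\varphi(h)=\psi(h/t)$, and take sup norms over $[-5R,5R]$. Let $\mathbb E_\pi$ denote the conditional expectation in (C), averaged over $x\sim\pi$. Since $\pi P=\pi$,
$$
\sum_\tau\mathbb E_\pi\big[\varphi(h^\tau)-\varphi(h_b^{-\tau})\big]=0 .
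$$
By Lemma 4 and Cauchy–Schwarz, we may replace $h^\tau$ by $\hat h^\tau$ with negligible error.

Split the increment at $a_b=h_b^{-\tau}+\lambda$. The terms $\varphi(a_b)-\varphi(h_b^{-\tau})$ contribute $2\lambda\mu(\varphi')+O(\lambda^2\|\varphi''\|)$. In the terms $\varphi(\hat h^\tau)-\varphi(a_b)$ we make four replacements.

1. Replace the increment by the sum, over close children, of the one-child increments given by (7). By (8), the error is $O(R^3\|\varphi'\|)$.
2. Replace each $a_i$, including $a_b$, by $a_i-\lambda$. The error is $O(R\lambda\|\varphi'\|)$.
3. The close children at distance $s$, marked by their values of $h$, have intensity $\rho(x+s)\nu^-_{x+s}$ above $x$ and $(b-1)\rho(x-s)\nu^+_{x-s}/G(x)$ below $x$. Replace $x\pm s$ by $x$. By (3) and (4), the error is $O(R^{2+\beta}\|\varphi'\|)$.
4. Replace the laws $\nu_x^\pm$ of child $b$ and of the close child by $\mu$. After integration over $s$, the increment is Lipschitz in the two values with constant $CR\|\varphi'\|$. Since $\mathcal W\le2R$, Lemma 3 and Cauchy–Schwarz give $\int\omega(x)\mathcal W(\nu_x^\pm,\mu)\,\pi(dx)\le CR^{3/2}$. The error is $O(R^{5/2}\|\varphi'\|)$.

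A child above $x$ acts by a maximum for one value of $\tau$ and by a minimum for the other. The same is true of a child below $x$. After summing over $\tau$, each of the two operations therefore has total weight
$$
\int\rho(x)\Big(1+\frac{b-1}{G(x)}\Big)\pi(dx)=\frac Bm .
$$
The increments vanish for $s>2R$, so the $s$-integral extends to infinity. We obtain
$$
2\lambda\,\mu(\varphi')+\frac Bm\,(\mu\otimes\mu)(\mathcal A\varphi)=O\big(R^{2+\beta}\|\varphi'\|+\lambda^2\|\varphi''\|\big).
$$
Divide by $2\lambda/t=Bt/m$. The left side becomes the expression in the lemma. The right side becomes $O(\lambda^{\beta/2})$ times a power of $\ell$. ∎

**Proposition 6.** *The number $a$ in (2) exists and is unique. As $\lambda\downarrow0$, $Z_\lambda$ converges in law, with all moments, to a variable $Z$ satisfying $\mathbb E(Z+Z')_+=\kappa$.*

*Proof.* **Moments.** Take $\psi(z)=z_+^k$ with $k\ge3$. The maximum term in $\mathcal A\psi$ contributes at most $(z')_+^{k+1}/(k+1)$. The minimum term is nonpositive, and is at most $-kz_+^{k+1}/(k+1)$ when $z'\ge0$. Since $\mathbb P(Z_\lambda\ge0)\ge1/2$, Lemma 5 gives
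$$
\frac{k/2-1}{k+1}\,\mathbb E(Z_\lambda)_+^{k+1}\le k\,\mathbb E(Z_\lambda)_+^{k-1}+o(1).
$$
By Hölder's inequality, all moments of $(Z_\lambda)_+$ stay bounded. Taking $\psi(z)=z_-^k$ gives
$$
k\,\mathbb E(Z_\lambda)_-^{k-1}\le\frac{\mathbb E(Z_\lambda)_+^{k+1}}{k+1}+o(1).
$$
So all moments of $Z_\lambda$ stay bounded.

**The limit equation.** Let $Z$ be a subsequential limit. Put
$$
H(y)=\mathbb P(Z>y),\quad I(y)=\mathbb E(Z-y)_+,\quad K(y)=H(-y),\quad J(y)=I(-y).
$$
For compactly supported $\psi'$, Lemma 5 and Fubini's theorem give
$$
\mathbb E\psi'(Z)+\int\psi'(y)\big[(1-H)I-HJ\big](y)\,dy=0 .
$$
So $Z$ has density $HJ-(1-H)I$. In particular $H$ is continuous, hence $C^1$, and
$$
I'=-H,\quad J'=K,\quad H'=I-H(I+J),\quad K'=K(I+J)-J .
$$
These equations imply $(HK-IJ)'=0$. Both products tend to zero at $+\infty$, because $\mathbb EZ^2<\infty$. Thus
$$
HK=IJ .
$$
At $y=0$ this shows that $H,K,I,J$ have a common value $a\ge1/2$.

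On $[0,\infty)$ we have $J,K\ge a$. Setting $q=K/J$ gives exactly (2), with $I>0$ and $qJ=K\to1$. Moreover,
$$
\mathbb E(Z+Z')_+=\int_{\mathbb R}H(y)H(-y)\,dy=2\int_0^\infty IJ .
$$

**Uniqueness.** Take two positive solutions of (2), with initial values $a<\tilde a$. The function $\tilde q-q$ starts at zero with positive derivative. While it is positive, the ratios $\tilde I/I$ and $\tilde J/J$ increase from $\tilde a/a$. At a first return to zero, its derivative would be $q(\tilde I+\tilde J-I-J)>0$, which is impossible.

Hence $\tilde q\tilde J\ge(\tilde a/a)\,qJ$ everywhere, and the two products cannot both tend to 1. So $a$ is unique. It determines $H=I/q$ and $K=qJ$ on $[0,\infty)$, and therefore the law of $Z$. ∎

Let $D_\lambda=\frac12\mathbf Q[ov\in M_\lambda\setminus M]$. By (10) and (12),
$$
2D_\lambda=\iint f(x)f(y)\int_0^{3R}p(x+y+s)\,(\mu_x^-\otimes\mu_y^-)(h+h'+\lambda>s)\,ds\,dx\,dy+O(\lambda^\infty).
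$$
By (4), replacing $p(x+y+s)$ by $p(x+y)$ costs $O(R^{1+\beta})$. Both marginals of $p(x+y)f(x)f(y)\,dx\,dy$ equal $m\pi$. Lemma 3 therefore gives
$$
2D_\lambda=mt\,\mathbb E(Z_\lambda+Z_\lambda')_++O(R^{1+\beta}).
$$
By Proposition 6,
$$
D_\lambda\sim D_*\sqrt\lambda,\qquad D_*^2=\frac{\kappa^2m^3}{2B}.\tag{13}
$$

## 6. Duality on the tree

A *packing* is a measurable symmetric function $z(o,v)\in[0,1]$ of the marked tree with $\sum_{v\sim o}z(o,v)\le b$ almost surely. We identify $M$ and $M_\lambda$ with their indicators. Define
$$
\mathcal L(z)=\tfrac12\mathbf Q[z\xi],\qquad D(z)=\tfrac12\mathbf Q[z\mathbf 1_{ov\notin M}],\qquad \operatorname{def}(z)=b-\mathbf Q[z].
$$
We consider only packings with $\mathcal L(z)<\infty$. A packing is *full* if $\operatorname{def}(z)=0$. It is *intrinsic* if it is a function of the edge lengths alone. Let $\mathcal Z$ be the convex set of full intrinsic packings.

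By (12) and the sentence after it, $\mathcal L(M_\lambda)\le C$ and $\operatorname{def}(M_\lambda)$ is negligible. The next lemma adapts Aldous's optimality argument [2].

**Lemma 7.** (a) *Every packing satisfies $\mathcal L(z)\ge\mathcal L(M)-C\sqrt{\operatorname{def}(z)}$.*

(b) *Uniformly over full packings with $\mathcal L(z)\le\mathcal L(M)+b$,*
$$
\mathcal L(z)-2\lambda D(z)\ge\mathcal L(M_\lambda)-2\lambda D_\lambda-O(\lambda^\infty).
$$

*Proof.* For $e=ov$, put $A_e=\eta'_{v\to o}+X_{o\to v}-\tau_e\hat h_{o\to v}$. Let $y$ be the sum of the $b$-th and $(b+1)$-st smallest incoming $\eta'$ at $o$. By (9), $A_e\le y$ if $o$ selects $e$, and $A_e\ge y$ otherwise. Therefore
$$
\sum_{e\ni o}z_eA_e\ \ge\sum_{e\text{ selected by }o}A_e-|y|\Big(b-\sum_{e\ni o}z_e\Big).\tag{14}
$$
With $X'_{u\to v}=X_{u\to v}-\tau_eh_{u\to v}$, we have
$$
A_e=\xi_e+\lambda\tau_e+(X'_{o\to v}-X'_{v\to o})+O(\lambda\mathbf 1_{\rm faulty}).
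$$

The quantities $|y|$, $|X'_{o\to v}|$, and $|A_e|$ for selected $e$, are bounded by $C(1+|\eta_1|+|\eta_{b+1}|)$. This variable is square integrable. So the antisymmetric term in $A_e$ is integrable against any packing, and its $\mathbf Q$-integral is zero.

By (12) and Cauchy–Schwarz, we may replace the selected edges in (14) by the edges of $M_\lambda$, with negligible error in expectation. Now take expectations and use
$$
\tfrac12\mathbf Q[z(\xi+\lambda\tau)]=\mathcal L(z)-2\lambda D(z)+\tfrac\lambda2\big(b-\operatorname{def}(z)\big).
$$
This proves (b). For (a), run the same argument with $\lambda=0$ and $h=\hat h=0$, and bound the last term of (14) by Cauchy–Schwarz. ∎

Define
$$
\varepsilon(\delta)=\inf\{\mathcal L(z)-\mathcal L(M):z\in\mathcal Z,\ D(z)\ge\delta\},\qquad \Gamma(\lambda)=\sup_{z\in\mathcal Z}\{2\lambda D(z)-\mathcal L(z)+\mathcal L(M)\}.
$$
Both functions are convex. They involve only the joint law of the lengths and $M$, which does not depend on $\lambda$.

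The conditional expectation $\bar z$ of $\mathbf 1_M$ given the lengths lies in $\mathcal Z$, and $\mathcal L(\bar z)=\mathcal L(M)$. So $\Gamma\ge0$, and packings with $\mathcal L(z)>\mathcal L(M)+b$ do not affect the supremum. By Lemma 7(b), then Lemma 7(a) applied to $M_\lambda$, and then (13),
$$
\Gamma(\lambda)\le2\lambda D_\lambda-\mathcal L(M_\lambda)+\mathcal L(M)+O(\lambda^\infty)\le C\lambda^{3/2}.\tag{15}
$$
Choosing $\lambda=cD(z)^2$ with $c$ small gives
$$
\mathcal L(z)-\mathcal L(M)\ge cD(z)^3\qquad(z\in\mathcal Z).\tag{16}
$$
In particular $0=D(\bar z)=\frac12\mathbf Q[\bar z(1-\bar z)]$. So **$M$ is intrinsic**, and it is the unique minimizer of $\mathcal L$ in $\mathcal Z$.

## 7. From the tree to finite graphs

We may write $l_e=\Phi(E_e)$, where the $E_e$ are independent standard exponentials, $\Phi$ is nondecreasing, and $\Phi(s)\sim s^{1/d}$ as $s\downarrow0$. "With high probability" (w.h.p.) refers to $n\to\infty$ with all other parameters fixed.

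A *partial solution* is a matching if $b=1$. If $b=2$, it is a spanning union of vertex-disjoint paths, where single vertices count as paths. If it has $bn/2-r$ edges, we say that $r$ edges are *missing*.

### Completing a partial solution

**Lemma 8.** *Let $\alpha>0$ be small, and fix a partial solution with at most $\alpha n$ missing edges. W.h.p., uniformly in this choice, it can be made into a solution by deleting at most $C\alpha n$ edges and adding edges of total length at most $C\sqrt\alpha\,n$.*

*Proof.* We construct a random completion whose law is well spread out. We then find a cheap completion in its support, by the iteration of Frankston, Kahn, Narayanan and Park [7] with the minimal fragments of Park and Pham [10].

**A random completion.** Delete edges until $r=\lfloor\alpha n\rfloor$ are missing. A vertex of degree $j$ carries $b-j$ *stubs*, so there are $2r$ stubs. Fix a set $\mathcal N$ of at least $n/4$ vertex-disjoint edges of the partial solution that avoid the vertices carrying stubs. Let $k=\lceil2/d\rceil$.

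To *shift* a stub at $x$, choose an unused edge $yz\in\mathcal N$ uniformly, delete it, and add $xy$. The stub moves to $z$. In the bipartite case, take $y$ on the side opposite to $x$. For the TSP, take $y$ outside the component of $x$ after the deletion. We then still have a partial solution.

Shift each stub $k$ times, in a fixed order. For small $\alpha$, each choice has conditional probability at most $8/n$. Finally, join the stubs by $r$ *closing edges*, uniformly among the ways that produce a solution. In our three problems there are $(2r-1)!!$, $r!$ and $2^{r-1}(r-1)!$ such ways. In each case, any $j$ specified closing edges occur with conditional probability at most $(r-j)!/r!\le(e/r)^j$.

Let $S$ be the set of added edges. It has size $L=(2k+1)r$. We claim that for every edge set $T$,
$$
\mathbb P(T\subset S)\le q^{|T|},\qquad q=C\alpha^{-1/k}/n.\tag{17}
$$

Specify which edges of $T$ are closing edges, and orient the others as $x\to y$. There are at most $3^{|T|}$ choices. Suppose there are $j_1$ shift edges and $j_2$ closing edges. If this pattern occurs, every edge of $\mathcal N$ meeting $T$ must have been chosen at some step. Of these edges, $j_1$ contain the head of a shift edge of $T$. Call the others *free*, and let $u\le2|T|$ be their number.

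Now specify the steps at which the free edges were chosen, in at most $(2kr)^u$ ways. For each shift edge leaving an original stub position, specify the stub, in at most $2^{|T|}$ ways in total. This determines the steps of all $u+j_1$ edges.

Tracing backwards from one end of a closing edge, we meet either a free edge or $k$ shift edges of $T$. Different closing edges use different stubs, so $u+j_1/k\ge j_2$. The probability of the pattern is thus at most
$$
2^{|T|}(2kr)^u(8/n)^{u+j_1}(e/r)^{j_2}\le(C/n)^{|T|}\alpha^{u-j_2}\le(C\alpha^{-1/k}/n)^{|T|}.
$$
This proves (17).

**A cheap completion.** Put $L_i=L2^{-i}$, and let $i_*$ be the first $i$ with $L_i<1$. Regard each $E_e$ as the first point of a unit-rate Poisson process. Consecutive time intervals give independent random edge sets $W_1,\dots,W_{i_*}$, where $W_i$ has density $p_i=64iq=o(1)$, and $E_e\le128i^2q$ on $W_i$.

We maintain a sub-probability measure on edge sets, starting from the law of $S$. Before round $i$ it is supported on sets of size at most $L_{i-1}$, and the supersets of any $T$ have mass at most $q^{|T|}$.

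For $A$ in the support, let $A^*$ be a smallest set of the form $A'\setminus W_i$, where $A'$ is in the support and $A'\subset A\cup W_i$. Discard $A$ if $|A^*|>L_i$. Otherwise replace it by $A^*$. Since $A^*\subset A$, both properties persist.

The expected mass discarded is at most $\sum\mathbb P(W_i=W)\,q^{|T|}$. The sum is over pairs $(W,T)$ such that $|T|>L_i$ and $T=A^*$ for some $A$ when $W_i=W$. Put $U=W\cup T$. Then $\mathbb P(W_i=W)\le p_i^{-|T|}\,\mathbb P(W_i=U)$.

The set $U$ contains a member of the support. Fix one, $A_U$, depending only on $U$. Minimality of $T$ forces $A_U\setminus W=T$, so $T\subset A_U$. Each $U$ therefore arises from at most $2^{L_{i-1}}$ pairs. The expected mass discarded is at most
$$
2^{L_{i-1}}(64i)^{-L_i}=(16i)^{-L_i}.
$$
Since $L_i\ge2^{i_*-i-1}$ and $i_*\to\infty$, these bounds sum to $o(1)$.

So w.h.p. some set survives all rounds, and it is empty. Unwinding the construction gives a possible value of $S$ that is a union, over $i$, of at most $L_{i-1}$ edges of $W_i$. For large $n$ its length is at most
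$$
\sum_i2L_{i-1}(128i^2qn)^{1/d}\le C\alpha^{1-1/(kd)}n\le C\sqrt\alpha\,n.\qquad∎
$$

### Local limits and rounding

Call a deterministic sequence of instances *tree-like* if, for each $r$, the network of edges of length at most $r$, seen from a uniform vertex, converges locally to the corresponding part of the PWIT. It is standard that this convergence holds in probability for our random instances; see [1, 6] and [12, arXiv version, §2.4]. So every subsequence has a further subsequence that is almost surely tree-like. We use this to pass between deterministic and w.h.p. statements.

A bounded function $g$ of a directed edge $e$ is *local* if, for some $r$:

- it depends only on the part of the network reachable from $e$ by at most $r$ edges of length at most $r$, and is a.e. continuous in those lengths;
- it vanishes unless $\xi_e\le r$ and each end of $e$ meets at most $r$ edges of length at most $\xi_e$.

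Local functions are dense in $L^1((1+\xi)\mathbf Q)$. Along a tree-like sequence, $n^{-1}\sum_{(u,v)}g(u,v)\to\mathbf Q[g]$.

**Lemma 9.** *Fix a tree-like sequence.*

(a) *If $F_n$ are solutions of length $O(n)$, then along a subsequence there is $z\in\mathcal Z$ such that*
$$
\frac1n\sum_{(u,v):\,uv\in F_n}g(u,v)\to\mathbf Q[zg]\quad\text{for all local }g,\qquad \mathcal L(z)\le\liminf\frac{\operatorname{len}F_n}n .
$$

(b) *Let $z$ be an intrinsic packing. Let $g$ be symmetric, local and $[0,1]$-valued, with $\mathbf Q[(1+\xi)|g-z|]\le\zeta$. Given any edge sets $U_n$, there are partial solutions $F_n$ with at most $\frac12(\operatorname{def}(z)+3\zeta+o(1))n$ missing edges such that*
$$
\operatorname{len}F_n\le(\mathcal L(z)+\zeta+o(1))n,\qquad |F_n\setminus U_n|\ge\sum_{e\notin U_n}g(e)-(\zeta+o(1))n .
$$

*Proof.* (a) A diagonal argument gives a limiting linear functional on local functions. For $g\ge0$ it lies between $0$ and $\mathbf Q[g]$. So it has a symmetric density $z\in[0,1]$ that depends only on the lengths. Testing against local functions of the vertex $u$, multiplied by local cutoffs increasing to 1, gives $\sum_{v\sim o}z(o,v)\le b$.

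No mass is lost in the limit. Indeed, only $O(n/T)$ edges of $F_n$ are longer than $T$, the degrees of $F_n$ are bounded, and few vertices meet very many edges shorter than $T$. Hence $\mathbf Q[z]=b$. The length bound follows by truncation and monotone convergence.

(b) The total excess $\sum_v(\sum_{e\ni v}g(e)-b)_+$ is at most $(\zeta+o(1))n$. Reduce the weights $g(e)$ by at most this total amount, so that all weighted degrees are at most $b$.

Consider all $[0,1]$-valued weightings of the edges of length at most $r$ that have degrees at most $b$, and that have the same total weight, length and weight outside $U_n$ as the reduced weighting. Take an extreme point of this polytope.

The number of fractional edges is at most three more than the number of saturated vertices meeting them. Each such vertex meets at least two fractional edges. So, after discarding $O(1)$ edges, the fractional edges form disjoint paths and cycles on which the weights alternate between some $s$ and $1-s$. Each vertex on them has $b-1$ edges of weight one.

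A tree-like sequence has $o(n)$ vertex-disjoint cycles of any bounded size among these edges. Discarding $o(n)$ further edges therefore leaves only fractional paths, each with at most $\sqrt n$ edges. On each path independently, keep one of the two alternating classes, with probabilities $s$ and $1-s$. By Chebyshev's inequality, some outcome preserves the three totals up to $o(n)$. If $b=2$, finally delete one edge from each of the $o(n)$ cycles. ∎

### Realizing a packing

**Proposition 10.** *Let $\gamma=\min(1/4,d/12)$.*

(a) *$\operatorname{len}F_n^*/n\to\mathcal L(M)$ in probability.*

(b) *For each $\delta>0$ and each $s<\varepsilon(\delta)$, w.h.p. $\varepsilon_n(\delta)>s$.*

(c) *Let $z$ be an intrinsic packing, and let $\alpha>\operatorname{def}(z)$ be small. W.h.p. there is a solution $F$ with*
$$
\operatorname{len}F/n\le\mathcal L(z)+C\alpha^\gamma(1+\mathcal L(z)),\qquad |F\setminus F_n^*|/n\ge D(z)-C\alpha^\gamma .
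$$
*There is also $z'\in\mathcal Z$ for which $\mathcal L(z')$ and $D(z')$ satisfy the same bounds.*

*Proof.* **The length bound in (c).** Put $\theta=\alpha^{d/4}$. Write $E_e=\min(E_e'/(1-\theta),\,E_e''/\theta)$, with independent standard exponentials $E_e',E_e''$. The two terms define independent systems of lengths $\xi',\xi''\ge\xi$. Both $(1-\theta)^{1/d}\xi'$ and $\theta^{1/d}\xi''$ are instances of our model.

Apply Lemma 9(b) to the first instance, with $\zeta=\alpha/4$. The resulting partial solution is independent of the second instance, so we can complete it by Lemma 8. W.h.p. this gives a solution with
$$
\operatorname{len}F/n\le(1-\theta)^{-1/d}(\mathcal L(z)+\alpha)+C\theta^{-1/d}\sqrt\alpha,
$$
which is the required length bound.

**Parts (a) and (b).** Taking $z=M$ and $\alpha\downarrow0$ gives the upper bound in (a). Lemmas 9(a) and 7(a) give the lower bound.

Now consider a tree-like sequence along which $\operatorname{len}F_n^*/n\to\mathcal L(M)$. By (16), every limit of $F_n^*$ in Lemma 9(a) equals $M$. For symmetric local $g$ with values in $[0,1]$, we have $|\mathbf 1_{F_n^*}-g|=\mathbf 1_{F_n^*}+g-2g\mathbf 1_{F_n^*}$. Therefore
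$$
\frac2n\sum_e|\mathbf 1_{F_n^*}(e)-g(e)|\to\mathbf Q\big[|\mathbf 1_M-g|\big].\tag{18}
$$
The right side can be made arbitrarily small, because $M$ is intrinsic. So whenever solutions $F_n$ converge to $z$ as in Lemma 9(a),
$$
|F_n\setminus F_n^*|/n\to D(z).\tag{19}
$$
Together with Lemma 9(a), this proves (b).

**The distance bound in (c).** In the construction above, let $U_n$ be the optimum for $\xi'$. By (18) for that instance, w.h.p. $|F\setminus U_n|\ge(D(z)-C\alpha)n$.

By (a), the $\xi$-length of $U_n$ exceeds the optimum by at most $C\theta n$ w.h.p. Then (b) and (16) give $|F_n^*\setminus U_n|=|U_n\setminus F_n^*|\le C\theta^{1/3}n$. This proves the distance bound. Lemma 9(a) and (19) then supply $z'$. ∎

## 8. Proof of Theorem 1

**Existence of the limit.** We first check that $\varepsilon(\delta)<\infty$ for $\delta<b/2$. Fix an integer $K$ and write $E_e=\min_{j\le K}KE_e^{(j)}$, with independent standard exponentials. This gives $K$ independent systems of lengths, each dominating $\xi$. By Proposition 10(a), their optimal solutions have length $O(n)$ w.h.p.

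Break ties uniformly. These solutions are then independent, and each contains a given edge with probability $O(1/n)$. So their pairwise intersections have size $o(n)$ w.h.p., and one of them shares at most $bn/(2K)+o(n)$ edges with $F_n^*$. For large $K$, Proposition 10(b) now gives $\varepsilon(\delta)<\infty$.

The convex function $\varepsilon$ is therefore continuous on $(0,b/2)$, and it is positive by (16). For any $\delta'>\delta$ and $s>\varepsilon(\delta')$, Proposition 10(a) and (c) give $\varepsilon_n(\delta)<s$ w.h.p. Together with Proposition 10(b) and continuity, this proves $\varepsilon_n(\delta)\to\varepsilon(\delta)$ in probability.

**Asymptotics.** Since $M$ is intrinsic, the conditional expectation of $\mathbf 1_{M_\lambda}$ given the lengths has the same values of $\mathcal L$, $D$ and $\operatorname{def}$ as $M_\lambda$. Apply Proposition 10(c) to it, with the negligible value $\alpha=\operatorname{def}(M_\lambda)+e^{-1/\lambda}$. We obtain $z_\lambda\in\mathcal Z$ with
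$$
\mathcal L(z_\lambda)\le\mathcal L(M_\lambda)+O(\lambda^\infty),\qquad D(z_\lambda)\ge D_\lambda-O(\lambda^\infty).\tag{20}
$$
Combining this with (15) gives
$$
\Gamma(\lambda)=2\lambda D_\lambda-\mathcal L(M_\lambda)+\mathcal L(M)+O(\lambda^\infty),\tag{21}
$$
and, for $0<\lambda'\le2\lambda$,
$$
\Gamma(\lambda')\ge\Gamma(\lambda)+2(\lambda'-\lambda)D_\lambda-O(\lambda^\infty).
$$

Take $\lambda'=(1\pm\zeta)\lambda$ with $\zeta>0$ fixed and small. By convexity, the right derivative of $\Gamma$ satisfies
$$
\Gamma'((1-\zeta)\lambda)-O(\lambda^\infty)\le2D_\lambda\le\Gamma'((1+\zeta)\lambda)+O(\lambda^\infty).
$$
Since $\zeta$ is arbitrary, (13) gives $\Gamma'(\lambda)\sim2D_*\sqrt\lambda$. As $\Gamma(0+)=0$,
$$
\Gamma(\lambda)\sim\tfrac43D_*\lambda^{3/2}.
$$

For the lower bound, use $\varepsilon(\delta)\ge2\lambda\delta-\Gamma(\lambda)$ with $\lambda=(\delta/D_*)^2$. This gives $\varepsilon(\delta)\ge(\frac23-o(1))\,\delta^3/D_*^2$.

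For the upper bound, take $\lambda=((1+\zeta)\delta/D_*)^2$. By (13) and (20), $D(z_\lambda)\ge\delta$ for small $\delta$. By (20) and (21),
$$
\varepsilon(\delta)\le2\lambda D_\lambda-\Gamma(\lambda)+O(\lambda^\infty)=\big(\tfrac23+o(1)\big)(1+\zeta)^3\,\delta^3/D_*^2 .
$$
Letting $\zeta\downarrow0$, we conclude that
$$
\varepsilon(\delta)\sim\frac{2\delta^3}{3D_*^2}=\frac{4B}{3\kappa^2m^3}\,\delta^3.\qquad∎
$$

## References

1. D. Aldous, Asymptotics in the random assignment problem, *Probab. Theory Related Fields* 93 (1992), 507–534.
2. D. Aldous, The $\zeta(2)$ limit in the random assignment problem, *Random Structures Algorithms* 18 (2001), 381–418.
3. D. Aldous, C. Bordenave and M. Lelarge, Near-minimal spanning trees: a scaling exponent in probability models, arXiv:math/0609547.
4. D. Aldous, C. Bordenave and M. Lelarge, Dynamic programming optimization over random data: the scaling exponent for near-optimal solutions, *SIAM J. Comput.* 38 (2009), 2382–2410.
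5. D. Aldous and A. G. Percus, Scaling and universality in continuous length combinatorial optimization, *Proc. Natl. Acad. Sci. USA* 100 (2003), 11211–11215.
6. D. Aldous and J. M. Steele, The objective method: probabilistic combinatorial optimization and local weak convergence, in *Probability on Discrete Structures*, Springer, 2004, 1–72.
7. K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, *Ann. of Math.* 194 (2021).
8. J. Larsson, The minimum perfect matching in pseudo-dimension $0<q<1$, *Combin. Probab. Comput.* 30 (2021).
9. A. Pagnani, G. Parisi and M. Ratiéville, Near-optimal configurations in mean-field disordered systems, *Phys. Rev. E* 68 (2003); arXiv:cond-mat/0307250.
10. J. Park and H. T. Pham, A proof of the Kahn–Kalai conjecture, *J. Amer. Math. Soc.* 37 (2024).
11. J. Wästlund, The mean field traveling salesman and related problems, *Acta Math.* 204 (2010), 91–150.
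12. J. Wästlund, Replica symmetry of the minimum matching, *Ann. of Math.* 175 (2012), 1061–1091. A longer version including the TSP is *Replica symmetry and combinatorial optimization*, arXiv:0908.1920.
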